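# The distance conjecture for Kaluza–Klein spectra of Calabi–Yau metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kaluza–Klein masses of unit-volume Calabi–Yau metrics decay exponentially with distance in moduli space, as the swampland distance conjecture predicts. The estimate is uniform on every connected moduli space of polarised Calabi–Yau manifolds. Its limiting exponent is optimal, and equals $1/\sqrt6$ for threefolds. We also treat simultaneous degenerations of the complex structure and the Kähler class, which covers the full moduli spaces of K3, the quintic and the tetraquadric. Conversely, the spectral gap of a closed Ricci-flat manifold never closes faster than exponentially. We deduce Wang's conjectured criterion for finite Weil–Petersson distance, for algebraic families with any number of parameters.

## 1 Introduction

Yau's theorem [Ya] puts a Ricci-flat metric in every Kähler class of a Calabi–Yau manifold. Let $m_1\le m_2\le\cdots$ be the square roots of the non-zero eigenvalues of its scalar Laplacian. In a string compactification these are the masses of the Kaluza–Klein gravitons.

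The distance conjecture of Ooguri and Vafa [OV] predicts that, at distance $T$ from a fixed point of moduli space, there is an infinite tower of states with masses of order $e^{-\alpha T}$. For compactifications to four dimensions, the bound $\alpha\ge1/\sqrt6$ was proposed in [ACE]. For the Kaluza–Klein tower this is a question in Riemannian geometry, about metrics that are not known explicitly. Evidence has come from three directions.

First, Ashmore and Ruehle [AR] computed the spectrum numerically on a one-parameter family of quintics and fitted a decay rate. Douglas, Gómez-Serrano, Lehmann, Platt and Qi [DGLPQ] point out that such computations have no error bounds. They take a first step by certifying one numerical metric, on the Fermat quartic.

Second, Hodge theory and intersection theory suggest towers of wrapped branes [GPV, LLW]. These arguments do not use the metric, and the existence of the states is a physical input. For conformal field theories, Ooguri and Wang [OW] proved the converse implication, that a closing gap lies at infinite distance.

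Third, there is a rigorous theory of polarised degenerations over a disc. Wang [Wa] determined when the origin is at finite distance, and this happens exactly when the diameter stays bounded [To, Ta]. Li and Tosatti [LT] found the growth of the diameter in the remaining cases. With classical eigenvalue estimates, their theorem gives exponential decay along each fixed algebraic curve. This is the closest earlier result to ours.

The conjecture, however, is one inequality on a whole moduli space. The constants in one-parameter results depend on the curve. Moreover, near a boundary divisor $t_1\cdots t_q=0$, a curve through the origin only meets the region where the numbers $\log|t_j|$ are comparable. We obtain a uniform inequality in three steps:

1. We show that $\log m_1$ is Lipschitz on any moduli space of Ricci-flat metrics. This reduces the problem to a dense set of rays.
2. Along such a ray we bound the distance from above, by averaging the Weil–Petersson potential.
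3. We bound the diameter from below, using a meromorphic function supplied by a valuation argument. This step couples the complex structure to the Kähler class.

For a smooth path $g_\sigma$ of unit-volume Ricci-flat metrics, write $\dot g=h+\mathcal L_Zg$ with $h$ divergence-free. Length is measured by
$$ds=\tfrac12\|h\|_{L^2}\,d\sigma. \tag{1.1}$$
This is the usual normalisation in reduced Planck units. For rectangular tori with sides $R_i$ it gives $ds^2=\sum(d\log R_i)^2$.

Let $\mathcal X\to S$ be a smooth projective family of connected $n$-folds with trivial canonical bundle, where $n\ge2$ and $S$ is smooth, connected and quasi-projective. Let $L_1,\dots,L_r$ be line bundles on $\mathcal X$ that are globally generated on each fibre, and whose product is ample on each fibre. To a point
$$P=(s,a)\in\mathcal P:=S\times\mathbb R_{>0}^r$$
we attach the unit-volume Ricci-flat Kähler metric on $X_s$ whose class is proportional to $\sum a_ic_1(L_i)$. Let $\operatorname{dist}$ be the infimum of the lengths of paths in $\mathcal P$. Our main result is the following.

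**Theorem 1.1.** *Fix $P_0\in\mathcal P$, and put*
$$\alpha_0=\frac1{\sqrt{2n}}\quad\text{if }r=1,\qquad\alpha_0=\frac1{\sqrt{2n(2n-1)}}\quad\text{if }r\ge2.$$
*For every $0<\alpha<\alpha_0$ there is a constant $C$ such that, for all $P\in\mathcal P$ and $k\ge1$,*
$$C^{-1}k^{1/(2n)}e^{-A\operatorname{dist}(P_0,P)}\ \le\ m_k(P)\ \le\ Ck\,e^{-\alpha\operatorname{dist}(P_0,P)}. \tag{1.2}$$
*Here $A$ depends only on $n$. Neither value of $\alpha_0$ can be increased.*

Taking $r=1$ and $S$ in a Hilbert scheme covers every connected moduli space of polarised Calabi–Yau manifolds. To reach all Kähler classes, consider the following condition on $X$:

$(*)$ On a very general deformation of $X$, there are finitely many globally generated line bundles such that every Kähler class is moved into the cone they span by some automorphism.

**Corollary 1.2.** *Let $X$ be a K3 surface, or a simply connected Calabi–Yau manifold with $h^{2,0}=0$ that satisfies $(*)$. Let $\mathcal M$ be the moduli space of unit-volume Ricci-flat metrics obtained by deforming its complex structure and Kähler class. Then (1.2) holds on all of $\mathcal M$, with the distance of $\mathcal M$, for every $\alpha<1/\sqrt{2n(2n-1)}$.*

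Condition $(*)$ is trivial when $b_2=1$, as for the quintic. By a theorem of Kollár [Bc, Appendix], it holds for anticanonical hypersurfaces of dimension at least three in products of projective spaces, such as the tetraquadric. The cone and semiampleness conjectures predict that it always holds. We have not been able to remove it. We also stress that the $m_k$ are classical masses, and we make no claim about string corrections.

The lower bound in (1.2) needs no complex structure. In particular it applies to holonomy $G_2$ and $\mathrm{Spin}(7)$.

**Theorem 1.3.** *Along a smooth path of unit-volume Ricci-flat metrics on a closed connected $d$-manifold, $\log m_1$ changes by at most $A$ times the length of the path, where $A$ depends only on $d$.*

This is a Riemannian counterpart of [OW]. In dimension four, Anderson [An] related $L^2$-distance to collapse.

Finally, let $o$ be a boundary point of a smooth compactification of $S$ with simple normal crossing boundary and unipotent local monodromy. Let $N_1,\dots,N_q$ be the monodromy logarithms at $o$, and let $F^n_o$ be the limit of $H^{n,0}$.

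**Corollary 1.4.** *Some path of finite Weil–Petersson length tends to $o$ if and only if $N_jF^n_o=0$ for all $j$.*

Wang [Wa] proved this for one parameter and conjectured it in general. Lee [Le] states the conjecture and proves special cases.

The paper is organised as follows.

- Section 2 proves Theorem 1.3 and bounds the diameter in terms of meromorphic functions.
- Section 3 estimates lengths in the Kähler and complex structure parameters.
- Section 4 compares distance and diameter along rays, and ends with the proof of (1.2).
- Section 5 proves optimality and the two corollaries.

## 2 Bounding geometric quantities

In this section $(X,g)$ is a closed connected Ricci-flat manifold of real dimension $d$, volume one and diameter $D$. Constants depend only on $d$.

### 2.1 Spectral gap bound

The estimates of Cheng [Ch] and Li–Yau [LY1, LY2] give
$$c\,k^{1/d}D^{-1}\le m_k\le C\,kD^{-1}. \tag{2.1}$$
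We write $\ell=-\log m_1$, so that $\ell=\log D+O(1)$.

*Proof of Theorem 1.3.* Let $f$ be a first eigenfunction with $\|f\|_{L^2}=1$. The gradient estimate of [LY1] gives $|\nabla f|\le m_1\|f\|_\infty$. Hence $|f|\ge\|f\|_\infty/2$ on a ball of radius $1/(2m_1)$. By (2.1) and Bishop–Gromov comparison, this ball has volume at least $c$. Thus $\|f\|_\infty\le A$ for some $A=A(d)$.

The function $m_1^2$ is locally Lipschitz along the path. Consider a time at which it is differentiable. After pulling back by diffeomorphisms, we may assume that $\dot g=h$ at this time. The linearised scalar curvature equation gives $\Delta\operatorname{tr}h=0$. Since the volume is fixed, $\operatorname{tr}h=0$.

The Rayleigh quotient of $f$ minus its mean bounds $m_1^2$ from above along the path, with equality at the given time. The two derivatives therefore agree, and
$$\left|\frac{d}{d\sigma}m_1^2\right|=\left|\int_Xh(\nabla f,\nabla f)\right|\le\|h\|_{L^2}\|\nabla f\|_\infty\|\nabla f\|_{L^2}\le A\,m_1^2\,\|h\|_{L^2}.$$
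Divide by $2m_1^2$ and integrate. ∎

### 2.2 Diameter bound

Suppose now that $g$ is Kähler, with Kähler form $\omega$ and $d=2n$. For a holomorphic line bundle $M$ and a non-zero meromorphic function $\varphi$, put
$$\deg M=c_1(M)\cdot[\omega]^{n-1},\qquad\operatorname{osc}\varphi=\inf_{\lambda\in\mathbb R}\int_X\bigl|\log|\varphi|-\lambda\bigr|.$$

Logarithms of sections were used to bound diameters in [LT]. Part (ii) of the next lemma is a variant of the Bourguignon–Li–Yau inequality [BLY].

**Lemma 2.1.**

(i) *If $\varphi$ is a quotient of two non-zero sections of $M$, then $\operatorname{osc}\varphi\le CD^2\deg M$.*

(ii) *If $h^0(M)\ge2$, then $D^2\deg M\ge c$.*

*Proof.* (i) The mean-zero Green function of $-\Delta$ is at least $-CD^2$ [BM]. Its $L^1$-norm in either variable is therefore at most $2CD^2$. By the Poincaré–Lelong formula, $\Delta\log|\varphi|$ is a signed measure of total variation at most $C\deg M$. Green's formula gives the claim.

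(ii) Take a non-constant quotient $\varphi$. It pushes the volume forward to an absolutely continuous probability measure on $\mathbb C$. Choose $R$ so that the largest mass of a disc of radius $R$ is $1/20$, and let $z_0$ be the centre of such a disc.

Seven discs of radius $R$ cover a disc of radius $2R$. So $|\varphi-z_0|\le R$ on a set of volume $1/20$, and $|\varphi-z_0|\ge2R$ on a set of volume at least $13/20$. Hence $\operatorname{osc}(\varphi-z_0)\ge(\log2)/20$, and (i) applies to $\varphi-z_0$. ∎

## 3 Bounding distances in moduli space

From now on, constants may depend on the family and on fixed charts. We discard any $L_i$ that is numerically trivial on the fibres, as it does not affect the metrics.

### 3.1 The line element

Let $\Omega$ be a local holomorphic family of holomorphic volume forms on the fibres. Put
$$\|\Omega\|^2=i^{n^2}\int_{X_s}\Omega\wedge\bar\Omega,\qquad V(a)=\Bigl(\sum a_ic_1(L_i)\Bigr)^n.$$
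The squared speed (1.1) of a path in $\mathcal P$ is
$$-2\,\partial\bar\partial\log\|\Omega\|^2(\dot s,\bar{\dot s})\ +\ \frac12\Bigl[-\partial_a^2\log V(\dot a,\dot a)-\frac1n\bigl(\partial_a\log V(\dot a)\bigr)^2\Bigr]. \tag{3.1}$$

This is standard [Be, Chapter 12], [Ti], and we only recall the source of the constants. The tensor $h$ is the orthogonal sum of an anti-Hermitian and a Hermitian part.

- The first part has eigenvalues $\pm2\lambda_k$, where $\lambda_k$ are the singular values of the harmonic Kodaira–Spencer form. Here $\int\sum\lambda_k^2=-\partial\bar\partial\log\|\Omega\|^2$.
- The second part has the eigenvalues of the primitive harmonic $(1,1)$-form that varies the normalised Kähler class, each taken twice.

Thus (3.1) is a product metric, possibly degenerate. Its first factor is the Weil–Petersson metric.

### 3.2 Bounds for the Kähler parameters

Write $a_i=e^{u_i}$, and relabel so that $u_1\ge\dots\ge u_r$. Let $M_i=L_1\otimes\dots\otimes L_i$, and let $\nu_i$ be the dimension of the image of the map it defines on a fibre. This is the numerical dimension of $M_i$, so it does not depend on the fibre. With $\nu_0=0$ and $\nu_r=n$, define
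$$b_k(u)=u_i\quad\text{for }\nu_{i-1}<k\le\nu_i,\qquad\bar b=\frac1n\sum_{k=1}^nb_k.$$

Equivalently, $b_k$ is the largest $\lambda$ for which $\bigotimes_{u_i\ge\lambda}L_i$ has numerical dimension at least $k$. So $b_k$ is positively homogeneous and $1$-Lipschitz in the maximum norm, and $b_1=\max u_i$.

**Lemma 3.1.**

(i) *We have $\log V=n\bar b+O(1)$. For the unit-volume metric, $\deg M_i\le Ce^{\bar b-u_i}$.*

(ii) *At fixed $s$ we have $ds\le C|du|$. If the $u_i$ are distinct, the squared speed of $\sigma\mapsto\sigma u$ tends to $\frac12\sum_k(b_k-\bar b)^2$ as $\sigma\to\infty$.*

(iii) *Every $u$ is at uniformly bounded distance from some $u'\ge0$ with $b_n(u')=0$.*

*Proof.* (i) Write $V=\sum_JV_Ja^J$, and represent $c_1(L_i)$ by a pulled-back Fubini–Study form $\vartheta_i\ge0$. All $V_J$ are non-negative. The form $\vartheta_1+\dots+\vartheta_i$ has generic rank $\nu_i$. Hence $V_J>0$ forces $J_1+\dots+J_i\le\nu_i$ for every $i$.

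For $J_i^*=\nu_i-\nu_{i-1}$, the form $\prod\vartheta_i^{J_i^*}$ is positive at a general point, so $V_{J^*}>0$. Summation by parts shows that $J^*$ maximises $J\cdot u$ among the exponents with $V_J>0$. It is the only maximiser if the $u_i$ are distinct. As $J^*\cdot u=n\bar b$, the first claim follows.

The class $\sum_ja_jc_1(L_j)-a_ic_1(M_i)$ is nef. This gives $\deg M_i\le CV^{1/n}/a_i$, which is the second claim.

(ii) Give $J$ the probability $V_Ja^J/V$. The bracket in (3.1) equals
$$\mathbb E\Bigl[\sum_iJ_i\dot u_i^2\Bigr]-\operatorname{Var}(J\cdot\dot u)-\frac1n\bigl(\mathbb E[J\cdot\dot u]\bigr)^2.$$
This is at most $C|\dot u|^2$. Along the ray the probability concentrates at $J^*$, which gives the stated limit.

(iii) Scaling $a$ does not change the metric, so assume $b_n(u)=0$. Put $u_i'=\max(u_i,0)$. Then $b_k(u')=b_k(u)$ for all $k$, and so $V(a')\le CV(a)$.

On the segment from $a$ to $a'$, parametrised by $[0,1]$, the function $V$ is a polynomial with non-negative coefficients. Hence $-(\log V)''\le(V'/V)^2\le C$, and the segment has bounded length. ∎

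### 3.3 Bounds for the complex structure parameters

Let $\bar S$ be a smooth compactification of $S$ with simple normal crossing boundary and unipotent local monodromy. Take a unit polydisc in $\bar S$ with coordinates $(t,w)$ and boundary $t_1\cdots t_q=0$. Write
$$t_j=e^{-y_j+i\theta_j},\qquad v_j=\log y_j,\qquad y_{\max}=\max_jy_j.$$
We work in the region where all $y_j\ge1$ and $w$ lies in a compact set. We use three known facts.

**(H1)** At fixed $a$ we have $ds\le C(|dv|+|d\theta|+|dw|)$. This follows from the Schwarz lemma for period maps [Sch].

**(H2)** The bundle of primitive $n$-th cohomology has a canonical extension to the polydisc, compatible with pull-back. The Gauss–Manin connection $\nabla$ has logarithmic poles, and its residues are the $N_j$ up to a constant factor. The bundle $H^{n,0}$ extends to a line subbundle, and we take $\Omega$ to be a frame of it. The Hodge metric and a smooth metric on the extension differ by a factor of at most $Cy_{\max}^C$ [Sch, CKS].

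**(H3)** Over a disc, let $l$ be the largest integer with $N^l\Omega(0)\ne0$. Then $\|\Omega\|^2$ is a polynomial of degree $l$ in $y$, up to a term that is exponentially small together with its derivatives. The origin is at finite distance exactly when $l=0$ [Wa].

Call an index $j$ *finite* if $N_j\Omega$ vanishes identically on $\{t_j=0\}$, and *infinite* otherwise.

**Lemma 3.2.** *Let $y_*$ be the maximum of $1$ and the $y_j$ with $j$ infinite. Setting $y_j=1$ for all finite $j$ moves a point by distance at most $C\log(2+\log y_*)$. It changes $\log\|\Omega\|$ by at most $Cy_*^C$.*

*Proof.* For finite $j$, the section $\nabla_{t_j\partial_{t_j}}\Omega$ is holomorphic and vanishes on $\{t_j=0\}$. By (H2),
$$\|\nabla_{t_j\partial_{t_j}}\Omega\|/\|\Omega\|\le Ce^{-y_j}y_{\max}^C.$$
Up to a constant, the left side bounds both the length of $\partial_{y_j}$ and $|\partial_{y_j}\log\|\Omega\||$.

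Replace each finite $y_j$ by $\min(y_j,\sigma)$, and let $\sigma$ decrease to $1$. Both the speed and the rate of change of $\log\|\Omega\|$ are at most $Ce^{-\sigma}(\sigma+y_*)^C$. Integration gives the second claim.

By (H1), the speed is also at most $C/\sigma$. Use this bound for $\sigma\le C'\log(2+y_*)$, with $C'$ large, and the exponential bound for larger $\sigma$. This gives the first claim. ∎

For fixed $w$, let $G(v)$ be the mean of $\log\|\Omega\|^2$ over the angles $\theta$.

**Lemma 3.3.**

(i) *For motion in $v$ at fixed $\theta,w,a$, the mean over $\theta$ of the squared speed is*
$$\frac12\Bigl(\sum_j\dot v_j^2\,\partial_jG-\sum_{j,k}\dot v_j\dot v_k\,\partial_j\partial_kG\Bigr).$$

(ii) *Suppose that, for the chosen $w$, the section $N_j\Omega$ is not identically zero on $\{t_j=0\}$. Then $G(v)\ge(1-o(1))v_j$ as $v_j\to\infty$, uniformly in the other coordinates $v_k\ge0$.*

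*Proof.* Write $F(y)=G(v)$. The $\theta$-derivatives in (3.1) have mean zero, so the mean squared speed is $-\frac12F''(\dot y,\dot y)$. The chain rule gives (i).

In particular $F$ is concave. By (H2) it is at least $-C\log y_{\max}-C$, so it is non-decreasing in each variable. In (ii) we may therefore put $y_k=1$ for $k\ne j$. For almost every choice of the angles $\theta_k$ with $k\ne j$, fact (H3) gives
$$\liminf_{v_j\to\infty}v_j^{-1}\log\|\Omega\|^2\ge1.$$
These quotients are uniformly bounded below by (H2), so Fatou's lemma proves (ii). ∎

## 4 Estimates along rays

### 4.1 Conventions

We use semistable reduction over a base of arbitrary dimension, due to Adiprasito, Liu and Temkin [ALT], following [AK]. It gives the following after a generically finite base change and a shrinking of $S$:

- The variety $S$ is the complement of a simple normal crossing divisor in a smooth projective variety $\bar S$.
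- There is a smooth projective variety $\mathcal X'\to\bar S$ which, over $S$, is smooth and maps birationally onto $\mathcal X$. The preimage of the boundary has simple normal crossings.
- Near each point $p\in\mathcal X'$ over $\{t=0\}$, there are coordinates $(z,\zeta,w)$ in which
$$t_j=\prod_{\mu\in I_j}z_\mu, \tag{4.1}$$
where $I_1,\dots,I_q$ partition the index set $I$ of the coordinates $z_\mu$, and $z(p)=0$.

The local monodromy is then unipotent. The new parameter space maps to the old one with dense image, and this map does not increase distances. By continuity, it suffices to prove the upper bound in (1.2) for the new family.

Finitely many regions as in Section 3.3 cover $S$. Fix one. We set $t_j=e^{-1}$ for the finite indices, and count these coordinates among the $w$, which now range over a small polydisc. So all of $1,\dots,q$ are infinite indices, and $q=0$ is allowed.

For $\xi=(u,v)\in\mathbb R^r\times[0,\infty)^q$, let $P(\xi)$ be the point with these coordinates, with $\theta=0$ and with $w$ at the centre of its polydisc. Put
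$$\delta(\xi)=\operatorname{dist}(P_0,P(\xi)),\qquad\ell(\xi)=-\log m_1(P(\xi)).$$
By Lemma 3.1(ii), (H1) and Theorem 1.3, both functions are Lipschitz in $\xi$. For the same reason, *changing $\theta$, or moving $w$ in a compact set, changes both by a bounded amount*. We may therefore choose $\theta$ and $w$ separately in each estimate.

Call $\xi$ *generic* if the $u_i$ are distinct and the $v_j$ are positive and linearly independent over $\mathbb Q$.

**Proposition 4.1.** *For generic $\xi$ there are numbers $c_1\ge\dots\ge c_n\ge0$, with $nc_1\ge v_j$ for all $j$, such that the vector $\rho\in\mathbb R^{2n}$ with entries*
$$\rho_k^\pm=\tfrac12\bigl(b_{n+1-k}-\bar b\pm c_k\bigr),\qquad1\le k\le n,$$
*satisfies*
$$\limsup_{\sigma\to\infty}\frac{\delta(\sigma\xi)}\sigma\le|\rho|,\qquad\liminf_{\sigma\to\infty}\frac{\ell(\sigma\xi)}\sigma\ge\max\rho.$$
*Here $|\rho|$ is the Euclidean norm.*

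These are the rates of a path of flat tori with sides $e^{\sigma\rho_k^\pm}$. The proof occupies the next three subsections. We fix $\xi$, and relabel so that $u_1>\dots>u_r$ and $v_1>\dots>v_q$. Constants there may depend on $\xi$. If $q=0$, we put all $c_k=0$, and only the arguments for the Kähler parameters are needed.

### 4.2 Construction of a chart of definite volume

We adapt the one-parameter computation of [BJ]. In a chart (4.1), omit one index from each $I_j$ and write
$$\Omega=\psi\ \bigwedge_{\mu\text{ not omitted}}\frac{dz_\mu}{z_\mu}\wedge d\zeta.$$
The omitted indices only affect the sign. By (H2), $\|\Omega\|^2$ is locally integrable on $\bar S$. By Fubini's theorem $\psi$ is locally square-integrable, so it extends holomorphically across $t_1\cdots t_q=0$.

For $p$ over $\{t=0\}$ with $\psi(p)\ne0$, let $K(p)=(|I_j|-1)_{j=1}^q$. Its entries sum to at most $n$. Let $\mathcal K$ be the finite set of all such vectors.

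**Lemma 4.2.** *For small $t$, locally uniformly in $w$,*
$$\|\Omega\|^2\le C\sum_{K\in\mathcal K}y^K+Cy_{\max}^n\sum_je^{-2y_j}.$$

*Proof.* By properness it suffices to integrate over one small chart (4.1). Expand $\psi=\sum_\beta\psi_\beta(\zeta,w)z^\beta$. Monomial ideals are finitely generated, so $|\psi|\le C\sum|z^\beta|$ for a finite set of exponents with $\psi_\beta\not\equiv0$.

For such an exponent, put $I_j'=\{\mu\in I_j:\beta_\mu=0\}$. If some $I_j'$ is empty, then $|z^\beta|\le|t_j|$. The contribution is then at most $Cy_{\max}^ne^{-2y_j}$.

Otherwise, choose the omitted indices in the sets $I_j'$. The contribution is then at most $C\prod_jy_j^{|I_j'|-1}$. The function $\psi$ is not identically zero on $\{z_\mu=0:\mu\in\bigcup I_j'\}$, and a general point $p'$ of this set has $K(p')=(|I_j'|-1)_j$. So this vector belongs to $\mathcal K$. ∎

The lower bound in (H2) shows that $\mathcal K$ is not empty. Let $K=K(p)$ be the unique element that maximises $K\cdot v$. For $w$ near $w(p)$, a small chart at $p$ contributes at least $cy^K$ to $\|\Omega\|^2$. Therefore
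$$C^{-1}y^K\le\|\Omega\|^2\le Cy^K \tag{4.2}$$
whenever $w$ is near $w(p)$ and $(\log y_j)_j$ lies far out in a small open cone around the ray through $v$.

The volume form of each of our metrics is $i^{n^2}\Omega\wedge\bar\Omega/\|\Omega\|^2$. In the chart at $p$, put
$$x_\mu=-\frac{\log|z_\mu|}{y_j}\quad\text{for }\mu\in I_j,\qquad\text{so that}\quad\sum_{\mu\in I_j}x_\mu=1. \tag{4.3}$$
By (4.2), the volume form in this chart is uniformly comparable to a fixed product measure. Its factors are Lebesgue measure on these simplices, Haar measure on the angles, and Lebesgue measure in $\zeta$.

Define $c_1\ge\dots\ge c_n$ by listing each $v_j$ exactly $K_j$ times and appending zeros. For general $w$ near $w(p)$, Lemma 3.3(ii) applies to every $j$. Comparing it with (4.2) gives
$$nc_1\ge K\cdot v\ge v_j\qquad\text{for all }j.$$

### 4.3 Estimate of the distance

Fix $w$ near $w(p)$. By (4.2), $G$ differs from the linear function with gradient $K$ by a bounded amount, far out in the cone. This gives no pointwise control of its derivatives. But the expression in Lemma 3.3(i) is linear in $G$ with constant coefficients, so we can average it.

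For $R\ge1$, let $\chi_R$ be a smooth probability density on the ball of radius $R$ in $\mathbb R^q$, obtained by dilating a fixed compactly supported one. Its first and second derivatives have $L^1$-norm $O(1/R)$.

Consider the paths $\sigma\mapsto v'+\sigma v$ at fixed $\theta$, where $v'$ has density $\chi_R$ and $\theta$ is uniform. They lie in the region of (4.2) once $\sigma\ge\sigma_R$. Integrating by parts in $v'$, we find that their mean squared speed is
$$\frac12\sum_jK_jv_j^2+O(1/R)=\frac12\sum_kc_k^2+O(1/R).$$
By Cauchy–Schwarz, one of these paths has length at most $\sigma\bigl(\frac12\sum c_k^2+C/R\bigr)^{1/2}$ on $[\sigma_R,\sigma]$. By (H1), its endpoints are within distance $CR$ of the corresponding points of the ray.

Let $\sigma\to\infty$ and then $R\to\infty$. Combining the result with Lemma 3.1(ii) in the product metric (3.1), we get
$$\limsup_{\sigma\to\infty}\frac{\delta(\sigma\xi)^2}{\sigma^2}\le\frac12\sum_kc_k^2+\frac12\sum_k(b_k-\bar b)^2=|\rho|^2. \tag{4.4}$$

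### 4.4 Estimate of the diameter

Along the ray we have $a_i=e^{\sigma u_i}$ and $y_j=e^{\sigma v_j}$. By (2.1), it remains to prove that for each $k$
$$\log D\ge\sigma\rho_k^+-C. \tag{4.5}$$

If $c_k=0$, apply Lemma 2.1(ii) to $L_1$. With Lemma 3.1(i) it gives $D^2\ge ce^{\sigma(b_1-\bar b)}$, which implies (4.5).

Suppose that $c_k>0$. By the definitions of $c_k$ and $b_{n+1-k}$, there are indices $l$ and $i$ with
$$c_k=v_l,\quad K_1+\dots+K_l\ge k,\qquad b_{n+1-k}=u_i,\quad n-\nu_i\le k-1. \tag{4.6}$$
So at least $k$ of the directions (4.3) have logarithmic length at least $y_l$, while the general fibre of the map defined by $M_i$ has dimension less than $k$. We show that this map detects one of those directions.

Let $E$ be the function field of $\mathcal X'$. Let $E_i$ be the subfield generated over $\mathbb C(S)$ by the quotients of sections of $M_i$ on the generic fibre. Then $E$ has transcendence degree $n-\nu_i$ over $E_i$.

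**Lemma 4.3.** *There are $\varphi\in E_i^*$ and a non-empty open set of values of $w$ such that $\operatorname{osc}\varphi\ge cy_l$ on the corresponding fibres, for all $\theta$ and all large $\sigma$.*

*Proof.* **A valuation.** Choose an interior point $x^*$ of the product of simplices (4.3), whose coordinates in each block $I_j$ are linearly independent over $\mathbb Q$. Write $\langle\beta,x\rangle_j=\sum_{\mu\in I_j}\beta_\mu x_\mu$. Order the exponents $\beta\in\mathbb Z^I$ lexicographically by
$$\bigl(\langle\beta,x^*\rangle_1,\dots,\langle\beta,x^*\rangle_q\bigr).$$

This is a monomial order. Assign to a non-zero holomorphic germ at $p$ the smallest exponent in its expansion in $z$. This defines a valuation $\operatorname{val}:E^*\to\mathbb Z^I$. It is surjective, because each $z_\mu$ is a unit times a rational function.

**Choice of the function.** Elements of $E$ whose values are linearly independent modulo $\operatorname{val}(E_i^*)$ are algebraically independent over $E_i$. Indeed, the terms of a polynomial relation would have distinct values. Hence $\operatorname{val}(E_i^*)$ has corank at most $n-\nu_i\le k-1$.

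The exponents that are constant on each of $I_1,\dots,I_l$ form a subgroup of corank $K_1+\dots+K_l\ge k$. This subgroup cannot contain $\operatorname{val}(E_i^*)$. So there is $\varphi\in E_i^*$ whose value $\beta$ is not constant on some $I_{j_0}$ with $j_0\le l$.

**Size of the function.** A germ of value $\gamma$ is its leading term plus finitely many terms $O(|z^{\gamma'}|)$ with $\gamma'>\gamma$. Let $I_j$ be the first block on which $\gamma'$ and $\gamma$ differ. Then $\langle\gamma'-\gamma,x\rangle_j\ge c>0$ for $x$ near $x^*$. Since $y_j/y_{j'}\to\infty$ for $j'>j$, it follows that $|z^{\gamma'-\gamma}|\to0$ uniformly for such $x$.

Apply this to a numerator and a denominator of $\varphi$. Restrict $(\zeta,w)$ to a small polydisc on which both leading coefficients are bounded away from zero. For $x$ in a fixed product neighbourhood of $x^*$, we obtain
$$\log|\varphi|=-\sum_jy_j\langle\beta,x\rangle_j+O(1).$$

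The affine function $\langle\beta,x\rangle_{j_0}$ is not constant on its simplex. Integrate first over that simplex, using the description of the volume form after (4.3). For every $\lambda\in\mathbb R$ this gives
$$\int\bigl|\log|\varphi|-\lambda\bigr|\ge cy_{j_0}-C.$$
As $y_{j_0}\ge y_l\to\infty$, the lemma follows. ∎

Over a dense Zariski open subset of $S$, the function $\varphi$ is a quotient of sections of one fixed power of $M_i$. For each $\sigma$ we can choose $\theta$ and $w$ as in Lemma 4.3 so that the base point lies in this subset. Lemmas 2.1(i), 3.1(i) and 4.3 then give
$$D^2\ge c\,y_l\,e^{\sigma(u_i-\bar b)}=c\,e^{2\sigma\rho_k^+},$$
where the equality uses (4.6). This proves (4.5) and completes the proof of Proposition 4.1. ∎

### 4.5 Summary

*Proof of (1.2).* The lower bound follows from Theorem 1.3 and (2.1). For the upper bound, it suffices by (2.1) to prove
$$\ell(P)\ge\alpha\operatorname{dist}(P_0,P)-C. \tag{4.7}$$

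We first compare the two rates in Proposition 4.1. Put $d=2n$ and $\rho_*=\max\rho$. The entries of $\rho$ sum to zero, so the non-negative numbers $\rho_*-\rho_k^\pm$ sum to $d\rho_*$. Hence
$$d\rho_*^2+|\rho|^2=\sum(\rho_*-\rho_k^\pm)^2\le d^2\rho_*^2.$$
If $r=1$, then $\rho_k^\pm=\pm c_k/2$, and so $|\rho|^2\le d\rho_*^2$. In both cases
$$\max\rho\ge\alpha_0|\rho|. \tag{4.8}$$

Let $\mathcal C$ be the closed cone of all $\xi=(u,v)$ with $u\ge0$, $v\ge0$ and $b_n(u)=0$. By Lemma 3.1(iii), Lemma 3.2 and (H1), every $P$ over our region lies within distance $C\log(2+|\xi|_\infty)$ of some $P(\xi)$ with $\xi\in\mathcal C$. The infinite coordinates $v_j$ of the two points agree.

Fix a small $\eta>0$. Cover the unit sphere of $\mathcal C$, in the maximum norm, by finitely many balls of radius $\eta$ that meet it and have generic centres. At each centre, either $b_1-b_n\ge1-2\eta$ or $nc_1\ge1-\eta$. By the formula for $|\rho|$ in (4.4), all centres have $|\rho|\ge c_*$, where $c_*>0$ does not depend on $\eta$.

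Given $P$ and $\xi$, let $\sigma=|\xi|_\infty$. We may assume $\sigma>0$. Take the vector $\rho$ of a centre within $\eta$ of $\xi/\sigma$. Proposition 4.1, inequality (4.8) and the Lipschitz bounds give
$$\begin{aligned}
\operatorname{dist}(P_0,P)&\le(|\rho|+C\eta)\,\sigma+C_\eta,\\
\ell(P)&\ge(\alpha_0|\rho|-C\eta)\,\sigma-C_\eta.
\end{aligned} \tag{4.9}$$
Here $C$ does not depend on $\eta$, and the logarithmic error has been absorbed into $\eta\sigma+C_\eta$.

Since $|\rho|\ge c_*$, for small $\eta$ we have $\alpha_0|\rho|-C\eta\ge\alpha(|\rho|+C\eta)$. This proves (4.7). ∎

## 5 Applications

### 5.1 Optimality of the exponents

For $r=1$, take the Dwork family
$$X_0^{n+2}+\dots+X_{n+1}^{n+2}=(n+2)\,\psi\,X_0\cdots X_{n+1}$$
with its hyperplane class. As $\psi\to\infty$, the integer in (H3) is $n$. By (3.1),
$$ds^2=\Bigl(\frac n2+O(y^{-1})\Bigr)\frac{dy^2+d\theta^2}{y^2},\qquad\text{so}\qquad\operatorname{dist}=\sqrt{n/2}\,\log y+O(1).$$
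Li and Tosatti [LT] prove that $D^2$ is comparable to $y$ for such a degeneration. Thus $m_1$ is comparable to $e^{-\operatorname{dist}/\sqrt{2n}}$. For $n=3$ this is the family studied in [AR], whose exact asymptotic rate is therefore $1/\sqrt6$.

For $r\ge2$, take $E^{n-1}\times E_\tau$, where $E$ is a fixed elliptic curve and $E_\tau$ varies over a modular curve. Let $L_1$ and $L_2$ be pulled back from very ample bundles on the two factors. Approach a cusp with $a_1/a_2=y$.

The unit-volume flat metric then has $2n-1$ sides comparable to $R=y^{1/(2n)}$, and one shorter side. So $m_1$ is comparable to $1/R$. By (3.1),
$$\operatorname{dist}=\Bigl(\frac12+\frac{n-1}{2n}\Bigr)^{1/2}\log y+O(1)=\sqrt{2n(2n-1)}\,\log R+O(1).$$
This completes the proof of Theorem 1.1. ∎

### 5.2 Points at finite distance

*Proof of Corollary 1.4.* Fix a polarisation, and take coordinates $(t,w)$ centred at $o$. If all $N_j\Omega(o)$ vanish, apply (H3) to the disc $t_1=\dots=t_q$, $w=0$. This gives a path of finite length.

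Conversely, suppose that $N_1\Omega(o)\ne0$, and that points $s_k\to o$ stay at bounded distance from a base point. By Lemma 3.3(ii), we can set $w=0$ and change the angles of $s_k$ so that $\|\Omega(s_k)\|\to\infty$. By (H1) the new points are still at bounded distance. So $\ell(s_k)$ is bounded, by Theorem 1.3.

Perturb these points slightly, and lift them to the base change of Section 4.1. A subsequence converges to a point over $o$. In a chart at that point, the pull-back of $\Omega$ is still a frame, by (H2).

The second inequality in (4.9) shows that all infinite coordinates $v_j$ in this chart are bounded along the subsequence. Lemma 3.2 then shows that $\|\Omega(s_k)\|$ is bounded, a contradiction. ∎

### 5.3 Full moduli spaces

*Proof of Corollary 1.2.* The lower bound follows from Theorem 1.3 and (2.1). We prove the upper bound.

**The case $h^{2,0}=0$.** It suffices to find a parameter space $\mathcal P$ with dense image in $\mathcal M$, since the map $\mathcal P\to\mathcal M$ does not increase distances.

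The local deformation spaces are smooth [Ti], and all line bundles deform. Ampleness is Zariski open. So the Kähler cone is locally constant outside a countable union of proper analytic subsets, and can only shrink on them.

Paths can be moved off these subsets. A dense subset of $\mathcal M$ is therefore reached by paths along which one fixed integral class stays ample. These metrics live on very general fibres of a single irreducible family, parametrised by an open subset of a Hilbert scheme.

A very general fibre is isomorphic, as an abstract scheme, to the geometric generic fibre. Hence the line bundles in $(*)$ exist on the geometric generic fibre. They spread out to fibrewise globally generated bundles over a generically finite cover of an open subset of the base, and they satisfy $(*)$ on very general fibres. Adding a very ample bundle gives the required $\mathcal P$.

**K3 surfaces.** The period map identifies $\mathcal M$ with an arithmetic quotient of the symmetric space of positive three-planes $\Sigma\subset H^2(X,\mathbb R)$, minus a subset of codimension three [Be, Chapter 12]. Removing this subset does not affect distances.

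By reduction theory [Bo], every point is at bounded distance from the image of one of finitely many flats. Such a flat consists of the planes spanned by
$$e^{\tau_i}\mathbf e_i+e^{-\tau_i}\mathbf f_i,\qquad i=1,2,3,$$
where $\mathbf e_i,\mathbf f_i$ are rational isotropic bases of three orthogonal hyperbolic planes, with $\mathbf e_i\cdot\mathbf f_i=1$. The metric (1.1) is the symmetric one. The Kähler part of (3.1) shows that it is normalised by $ds^2=\sum d\tau_i^2$.

Relabel so that $\tau_1=\max|\tau_i|$. The distance to the base point is then at most $\sqrt3\,\tau_1+C$. Let $\mathbf e$ be a fixed non-zero integral multiple of $\mathbf e_1$. Its projection to the period plane $\Sigma$ of the given metric has length at most $Ce^{-\tau_1}$. This projection is non-zero, because $\Sigma^\perp$ is negative definite.

Choose the parallel complex structure whose Kähler class is a positive multiple of the projection. Then $\mathbf e=c_1(M)$ for a line bundle with $0<\deg M\le Ce^{-\tau_1}$. As $\mathbf e^2=0$, Riemann–Roch gives $h^0(M)\ge2$. Lemma 2.1(ii) yields $D^2\ge ce^{\tau_1}$, and so
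$$m_k\le Ck\,e^{-\tau_1/2}\le Ck\,e^{-\operatorname{dist}/\sqrt{12}}.\qquad∎$$
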